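\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bW}{{\bf W}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\HS}{{\rm HS}}
\newcommand{\op}{{\rm op}}

\begin{document}
\small

\title{\bf The radius of the complex Banach--Mazur compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize\noindent Let $Y$ be an $n$-dimensional complex normed space. We show that there exists an $n$-dimensional complex normed space $X$ with
\begin{equation*}d(X,Y)\gr (1-o(1))\sqrt n .\end{equation*}
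Thus John's bound for the radius of the complex Banach--Mazur compactum is asymptotically exact. This gives a negative answer, for complex scalars, to a question of Lassak and Szarek. For real scalars we obtain the lower bound $(1/\sqrt2-o(1))\sqrt n$.
\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be $n$-dimensional normed spaces over ${\mathbb K}=\R$ or $\C$. Their Banach--Mazur distance $d(X,Y)$ is the infimum of $\|T\|\,\|T^{-1}\|$ over all ${\mathbb K}$-linear isomorphisms $T:X\to Y$. We study the radius of the Banach--Mazur compactum,
\begin{equation*}r_n({\mathbb K})=\min_Y\max_X\,d(X,Y).\end{equation*}
Choosing $Y=\ell_2^n$ and applying John's theorem \cite{John} (see \cite{TJ} for both fields), one gets $r_n({\mathbb K})\ls\sqrt n$. The order of this bound is correct, by the following result from \cite{Gluskin}.

\begin{theorem}[Gluskin]
For every $n$ there exist $n$-dimensional normed spaces $X_1,X_2$ with $d(X_1,X_2)\gr cn$, where $c>0$ is an absolute constant.
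\end{theorem}

Indeed, the triangle inequality gives $r_n\gr\sqrt{cn}$. To our knowledge, this is the best lower bound in the literature. There are reasons to suspect that the Euclidean space can be replaced by a better center. Stromquist \cite{Stromquist} proved that $r_2(\R)=\sqrt{3/2}$. Bourgain and Szarek \cite{BS} found spaces which are far from Euclidean and lie within $O(\sqrt n)$ of every $n$-dimensional space. In their recent survey, Lassak and Szarek \cite[Problem~7(ii)]{LS} ask whether $r_n(\R)\ls\theta\sqrt n$ for some absolute constant $\theta<1$. We settle the complex version of this question.

\begin{theorem}\label{th:complex}
We have $r_n(\C)=(1-o(1))\sqrt n$ as $n\to\infty$.
\end{theorem}

We do not settle the real case, which is the one stated in \cite{LS}. There we show that no $\theta<1/\sqrt2$ is possible.

\begin{theorem}\label{th:real}
We have $r_n(\R)\gr (1/\sqrt2-o(1))\sqrt n$ as $n\to\infty$.
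\end{theorem}

Both results are consequences of one statement about real spaces.

\begin{theorem}\label{th:main}
For every real normed space $Y$ of dimension $N$ there exists a real normed space $X$ of dimension $N$ such that
\begin{equation*}d(X,Y)\gr (1-o(1))\sqrt{N/2},\end{equation*}
where $o(1)\to0$ as $N\to\infty$, uniformly in $Y$. If $N$ is even, $X$ may be chosen to be the real space underlying a complex normed space.
\end{theorem}

Theorem~\ref{th:real} is the first assertion. Complex isomorphisms are also real isomorphisms, so the second assertion with $N=2n$ gives Theorem~\ref{th:complex}.

The space $X$ has to be at almost maximal distance from the Euclidean space, and this leaves little room for randomness. We index the coordinates by an affine plane of order $m\sim\sqrt{N/2}$, as Wocjan and Beth \cite{WB} did in order to construct mutually unbiased bases. On each line of the plane we choose two random orthogonal subspaces of about half the dimension. The first supplies points of the unit ball of $X$ and the second supplies functionals.

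We need vectors in these subspaces whose coordinates have almost constant modulus. The existence of such vectors is related to a theorem of Idel and Wolf \cite{IW}. In Section~3 we produce them as a Lipschitz image of a Gaussian vector, by a random walk in the spirit of Lovett and Meka \cite{LM} and of Subag \cite{Subag}. In Section~4 we define $X$ and reduce Theorem~\ref{th:main} to an inequality that must hold for all operators $T$.

The random subspaces have no more degrees of freedom than $T$, so Gluskin's union bound is not available at the precision that we need. In Section~5 we show that the expected norms which matter can be predicted from much less information than is needed to describe $T$. The argument uses the pinning method of Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. Its potential is the von Neumann entropy, as in the online learning of quantum states \cite{ACHKN}. We conclude by bounding the bias of the prediction through mutual information, following an idea of Russo and Zou \cite{RZ}.

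\section{Notation and background information}

We identify $\C^m$ with $\R^{2m}$. We write $\langle\cdot,\cdot\rangle$ for the real inner product, $\|\cdot\|_2$ for the Euclidean norm, and $\|\cdot\|_\op$, $\|\cdot\|_\HS$ for the Euclidean operator norm and the Hilbert--Schmidt norm. The transpose of $A$ is $A^t$. Products and functions of vectors in $\C^m$ are taken coordinatewise. The letters $G,G'$ denote independent standard Gaussian vectors of the appropriate dimension.

Throughout, $\varepsilon\in(0,1/10)$ is fixed and $m$ is a large prime. The positive constants $c,C$ may depend on $\varepsilon$ and may change from line to line. All $o(1)$ terms refer to $m\to\infty$ and are uniform in $Y$.

Let $h=(m-1)/2$, and let $\mu$ be the Haar probability measure on the Grassmannian of complex $h$-dimensional subspaces of $\C^m$. We use the metric $\|P_W-P_{W'}\|_\HS$, where $P_W$ is the orthogonal projection onto $W$. By concentration on the unitary group (see \cite[Chapter~5]{Meckes}), every $1$-Lipschitz function $f$ satisfies
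\begin{equation}\label{eq:conc}\mu(|f-\E f|\gr t)\ls 2e^{-c_0mt^2},\qquad t>0,\end{equation}
where $c_0>0$ is an absolute constant. In particular, if two Borel sets are at distance at least $\eta$, then one of them has measure at most $q=2e^{-c_0m\eta^2/4}$.

\begin{lemma}\label{lem:threshold}
Let ${\cal G}$ be a Borel set with $\mu({\cal G})>q$. Let $f,f':{\cal G}\to[0,\infty)$ be Borel functions such that $f(W)+f'(W')\gr\gamma$ whenever $\|P_W-P_{W'}\|_\HS\ls\eta$. Then there exists $r\in\R$ with $\mu(f<r)\ls q$ and $\mu(f'<\gamma-r)\ls q$.
\end{lemma}

\begin{proof}
Let $r=\sup\{s:\mu(f\ls s)\ls q\}$. Then $\mu(f<r)\ls q$. If $s>r$, the set $\{f\ls s\}$ has measure greater than $q$ and is at distance at least $\eta$ from $\{f'<\gamma-s\}$. So the latter set has measure at most $q$. Let $s\downarrow r$.
\end{proof}

We also need the complex form of Kashin's theorem \cite{Kashin}: with probability $1-o(1)$,
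\begin{equation}\label{eq:kashin}\|y\|_1\gr c_1\sqrt m\,\|y\|_2\quad\hbox{for all }y\in W^\perp,\end{equation}
where $c_1>0$ is a small absolute constant. The usual proof applies. The sphere of $W^\perp$ has a $c_1$-net of at most $(3/c_1)^{m+1}$ points. By a comparison of volumes, a uniformly distributed unit vector has $\|y\|_1\ls2c_1\sqrt m$ with probability at most $(C_1c_1)^{2m}$, where $C_1$ is absolute.

We write $I(A;Z)$ for mutual information. Besides the chain rule, we use three standard facts (see \cite{CT}).
\begin{enumerate}
\item[(I1)] If $A_1,\ldots,A_k$ are independent, then $\sum_iI(A_i;Z)\ls I(A_1,\ldots,A_k;Z)$.
\item[(I2)] If $x\in\R^N$ satisfies $\|x\|_2\ls L$, and $G$ is independent of $(A,x)$, then $I(A;x+G/N)\ls\frac N2\log(1+NL^2)$.
\item[(I3)] If an event has probability at most $p<1$ under the product of the laws of $A$ and $Z$, then its probability under their joint law is at most $(I(A;Z)+\log2)/\log(1/p)$.
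\end{enumerate}

Finally, for positive definite matrices $\rho,\rho'$ we set
\begin{equation*}{\cal D}(\rho'\|\rho)=\tr(\rho'\log\rho'-\rho'\log\rho-\rho'+\rho).\end{equation*}
We use Klein's inequality ${\cal D}\gr0$ and the Golden--Thompson inequality $\tr e^{A+B}\ls\tr(e^Ae^B)$ for symmetric matrices $A,B$ (see \cite{Carlen}).

\begin{lemma}\label{lem:GT}
If $A$ is symmetric and $s>0$ satisfies $s\|A\|_\op\ls1$, then
\begin{equation*}|\tr((\rho'-\rho)A)|\ls s^{-1}{\cal D}(\rho'\|\rho)+s\,\tr(\rho A^2).\end{equation*}
\end{lemma}

\begin{proof}
Since ${\cal D}(\rho'\|e^{\log\rho+sA})\gr0$, we have
\begin{equation*}s\,\tr(\rho'A)\ls{\cal D}(\rho'\|\rho)+\tr e^{\log\rho+sA}-\tr\rho\ls{\cal D}(\rho'\|\rho)+\tr\big(\rho(sA+s^2A^2)\big).\end{equation*}
The same holds with $-A$ in place of $A$.
\end{proof}

\section{Flat random vectors in random subspaces}

In this section we prove the following.

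\begin{proposition}\label{prop:flat}
There exists $b_0=b_0(\varepsilon)$ with the following property. For large $m$, set
\begin{equation*}\kappa=(\log m)^{b_0}/\sqrt m,\qquad\eta=\sqrt m/(\log m)^{b_0}.\end{equation*}
There exist an integer $D$, a Borel set ${\cal G}$ with $\mu({\cal G})\gr3/4$, and smooth maps $F_W:\R^D\to W$, $W\in{\cal G}$, which are Borel in $W$ and have bounded derivatives of all orders, such that:
\begin{enumerate}
\item[\rm(a)] $\|F_W(g)\|_\infty\ls1/\sqrt m$ for all $g$, and $\E F_W(G)=0$;
\item[\rm(b)] $F_W$ is $\kappa$-Lipschitz;
\item[\rm(c)] $\E\langle F_W(G),F_{W'}(G)\rangle\gr1-\varepsilon$ whenever $W,W'\in{\cal G}$ and $\|P_W-P_{W'}\|_\HS\ls\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $P=P_W$ and $P^\perp=I-P$. Let ${\mathbb T}^m$ be the torus and $Q$ the closed unit polydisc in $\C^m$. The number $\delta=\delta(\varepsilon)>0$ will be chosen in Step~4.

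\medskip\noindent{\it Step 1: the set ${\cal G}$.} For $\omega\in{\mathbb T}^m$ define an operator on $\R^m$ by
\begin{equation*}A_\omega x={\rm Re}\,\big(\overline\omega\,P(\omega x)\big).\end{equation*}
It is symmetric and $\langle A_\omega x,x\rangle=\|P(\omega x)\|_2^2$, so $0\ls A_\omega\ls I$. Its law under $\mu$ does not depend on $\omega$ and is invariant under permutations of the coordinates. Hence all diagonal entries of $A_\omega^j$ have the same expectation $a_j$.

We claim that for fixed $j\gr4$ and large $m$,
\begin{equation}\label{eq:aj}a_j\gr e^{-3}/j.\end{equation}
Take $\omega=(1,\ldots,1)$ and $k=\lceil m/j\rceil$. Generate $W$ as a uniform subspace of a uniform subspace $W_1$ of dimension $h+k$. The real space $W_1\cap\R^m$ has dimension at least $2(h+k)-m\gr k$. Given $W_1$, every unit vector $y$ in this space satisfies $\E\langle A_\omega y,y\rangle=h/(h+k)$. We apply Jensen's inequality and sum over $k$ orthonormal vectors. This gives $ma_j\gr k(h/(h+k))^j$, and \eqref{eq:aj} follows.

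Jensen's inequality also gives $a_{j+1}/a_j\gr a_j^{1/j}$. So we can fix $p=p(\delta)$ such that $a_{2p+1}/a_{2p}\gr1-\delta$ for all large $m$. Put $\Gamma_\omega=A_\omega^{2p}/a_{2p}$. By \eqref{eq:aj}, $\|\Gamma_\omega\|_\op\ls C$. Let ${\cal G}$ be the set of all $W$ which satisfy \eqref{eq:kashin} and
\begin{equation}\label{eq:good}\sum_{i=1}^m\big(\Gamma_\omega(i,i)-1\big)^2\ls\delta^2m,\qquad\tr\big((I-A_\omega)\Gamma_\omega\big)\ls2\delta m\qquad\hbox{for all }\omega\in{\mathbb T}^m.\end{equation}

Fix $\omega$, and fix $w\in\R^m$ with $\|w\|_2\ls\sqrt m$. The quantities $\sum_iw_i(\Gamma_\omega(i,i)-1)$ and $\tr((I-A_\omega)\Gamma_\omega)$ are $C\sqrt m$-Lipschitz functions of $W$. The first has mean $0$ and the second has mean at most $\delta m$. By \eqref{eq:conc}, each deviates from its mean by more than $\delta m/4$ with probability at most $2e^{-cm^2}$. Moreover, $\omega\mapsto A_\omega$ and $\omega\mapsto\Gamma_\omega$ are $C$-Lipschitz from $\|\cdot\|_\infty$ to $\|\cdot\|_\op$. A union bound over nets of cardinality $e^{Cm}$ for $w$ and $\omega$ shows that $\mu({\cal G})=1-o(1)$.

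\medskip\noindent{\it Step 2: a walk on the torus.} Let $R=\log m$, and let $\chi$ be the metric projection onto $RQ$. Let $g_0,\ldots,g_K$ be independent standard Gaussian vectors in $\R^m$. Set $\omega_0=e^{2\pi i\Phi(g_0)}$, where $\Phi$ is the Gaussian distribution function, so that $\omega_0$ is uniform on ${\mathbb T}^m$. For $0\ls k<K$ define
\begin{equation*}x_{k,0}=\chi(g_{k+1}),\qquad x_{k,r+1}={\rm Re}\,\big(\overline{\omega_k}\,\chi(P(\omega_kx_{k,r}))\big)\quad(0\ls r<p),\qquad\omega_{k+1}=\omega_k\exp\big(is\,a_{2p}^{-1/2}x_{k,p}\big).\end{equation*}
The constants $s\in(0,1)$ and $K$ will depend only on $\delta$.

Let $W\in{\cal G}$ and condition on $\omega_k=\omega$. Outside an event of probability at most $Cm\,e^{-R^2/4}=o(1)$, no truncation by $\chi$ takes place. Then $\omega_{k+1}=\omega e^{isy}$, where $y=a_{2p}^{-1/2}A_\omega^pg_{k+1}$ is a centered Gaussian vector with covariance $\Gamma_\omega$. Taylor's formula gives
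\begin{equation*}\|P^\perp(\omega e^{isy})\|_2^2=\|P^\perp\omega\|_2^2+2s\langle P^\perp\omega,iy\omega\rangle+s^2\Big(\langle(I-A_\omega)y,y\rangle-\sum_{i}w_iy_i^2\Big)+{\cal R},\end{equation*}
where $w={\rm Re}\,(\overline\omega\,P^\perp\omega)$ and $|{\cal R}|\ls s^3(\sqrt m\,\|y^3\|_2+\|y\|_2\|y^2\|_2)$. Note that $\sum_iw_i=\|P^\perp\omega\|_2^2$, that $\|w\|_2\ls\sqrt m$, and that $\E|{\cal R}|\ls C_ps^3m$. We choose $s$ so that $C_ps\ls\delta$. The exceptional event contributes $o(m)$. Therefore \eqref{eq:good} gives, for large $m$,
\begin{equation*}\E\|P^\perp\omega_{k+1}\|_2^2\ls(1-s^2)\,\E\|P^\perp\omega_k\|_2^2+5\delta s^2m.\end{equation*}
Choosing $K$ so that $(1-s^2)^K\ls\delta$, we get
\begin{equation}\label{eq:energy}\E\|P^\perp\omega_K\|_2^2\ls6\delta m.\end{equation}

\medskip\noindent{\it Step 3: stability.} Consider two runs of the walk, with data $(P,g)$ and $(P',g')$, where $g=(g_0,\ldots,g_K)\in\R^D$ and $D=(K+1)m$. The map $\chi$ is $1$-Lipschitz and $\|x_{k,r}\|_\infty\ls R$. Hence
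\begin{align*}\|x_{k,r+1}-x'_{k,r+1}\|_2&\ls\|x_{k,r}-x'_{k,r}\|_2+2R\|\omega_k-\omega_k'\|_2+\|(P-P')(\omega_kx_{k,r})\|_2,\\
\|\omega_{k+1}-\omega'_{k+1}\|_2&\ls\|\omega_k-\omega_k'\|_2+C\|x_{k,p}-x'_{k,p}\|_2.\end{align*}
Taking $P=P'$, we see that $\omega_k$ and $\omega_kx_{k,r}$ are $R^C$-Lipschitz functions of $g$. They have mean zero, because replacing $\omega_0$ by $-\omega_0$ changes the sign of each $\omega_k$ and leaves each $x_{k,r}$ unchanged. By the Gaussian Poincar\'e inequality, their covariance matrices have norm at most $R^C$. Thus $\E\|(P-P')(\omega_kx_{k,r})\|_2^2\ls R^C\|P-P'\|_\HS^2$. Now we take $g=g'$ in the two inequalities above and obtain
\begin{equation}\label{eq:stable}\E\|\omega_K-\omega_K'\|_2^2\ls R^C\|P-P'\|_\HS^2.\end{equation}

\medskip\noindent{\it Step 4: correction.} Let $W\in{\cal G}$, $\omega\in{\mathbb T}^m$ and $e=P^\perp\omega$. By \eqref{eq:kashin} and the Hahn--Banach theorem, there exists $e'\in e+W$ with $\|e'\|_\infty\ls\tau:=\|e\|_2/(c_1\sqrt m)$. This is the dual form of Kashin's theorem which is used in \cite{LV}. Then $(\omega-e')/(1+\tau)\in W\cap Q$, and hence
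\begin{equation*}{\rm dist}(\omega,W\cap Q)\ls2\tau\sqrt m=2c_1^{-1}\|P^\perp\omega\|_2.\end{equation*}
Let $\xi_W$ be the metric projection of $\omega_K$ onto $W\cap Q$. This projection is odd and $1$-Lipschitz, so $\xi_W$ is a centered $R^C$-Lipschitz function of $g$. By \eqref{eq:energy} we may fix $\delta$ so that $\E\|\xi_W-\omega_K\|_2^2\ls(\varepsilon/4)^2m$.

If $b_0$ is large enough and $\|P-P'\|_\HS\ls\eta$, then \eqref{eq:stable} gives $\E\|\omega_K-\omega_K'\|_2^2\ls(\varepsilon/4)^2m$. Consequently,
\begin{equation*}\E\langle\xi_W,\xi_{W'}\rangle\gr m-\sqrt m\,\E\|\omega_K-\xi_W\|_2-\sqrt m\,\E\|\omega_K-\xi_{W'}\|_2\gr(1-3\varepsilon/4)m.\end{equation*}
Finally, set $F_W(g)=m^{-1/2}\,\E\,\xi_W(\sqrt{1-\zeta}\,g+\sqrt\zeta\,G')$, where $\zeta=\zeta(m)>0$ is small. This map is smooth with bounded derivatives and takes values in $W$. It satisfies (a) and (b), after increasing $b_0$ if necessary. As $\zeta\to0$ it converges to $\xi_W/\sqrt m$ in $L_2$, uniformly in $W$, and this gives (c).
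\end{proof}

\section{Construction of the space and proof of Theorem~\ref{th:main}}

Let $Y=(\R^N,\|\cdot\|)$, and let $\|\cdot\|_*$ be the dual norm. Let $m$ be the largest prime with $2m^2\ls N$. By the prime number theorem, $m=(1-o(1))\sqrt{N/2}$. We identify the first $2m^2$ coordinates of $\R^N$ with the space of complex functions on ${\mathbb F}_m^2$. When $N$ is even we extend this complex structure to all of $\R^N$.

Let ${\cal L}$ be the set of the $m^2$ graphs of affine functions ${\mathbb F}_m\to{\mathbb F}_m$. We call them lines. Each $\ell\in{\cal L}$ defines an isometric embedding $\iota_\ell:\C^m\to\R^N$ onto the functions supported on $\ell$. We write $F_{\ell,W}=\iota_\ell F_W$.

A {\it configuration} is a family $\bW=(W_\ell,W'_\ell)_{\ell\in{\cal L}}$ of subspaces from ${\cal G}$ such that $W_\ell\perp W'_\ell$ for every $\ell$. Set $\lambda=10\sqrt{\log N}$. For $N\times N$ real matrices $T,S$ we define
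\begin{align*}\alpha_\bW(T)^2&=\max\Big\{\max_{\ell}\E\|TF_{\ell,W_\ell}(G)\|^2,\ \frac{\E\|TG\|^2}{\lambda^2N}\Big\},\\
\beta_\bW(S)^2&=\max\Big\{\max_{\ell}\E\|SF_{\ell,W'_\ell}(G)\|_*^2,\ \frac{\E\|SG\|_*^2}{\lambda^2N}\Big\}.\end{align*}
Both $\alpha_\bW$ and $\beta_\bW$ are norms on a space of dimension $N^2$.

\begin{lemma}\label{lem:X}
For every configuration $\bW$ there exists an $N$-dimensional space $X$, which is complex if $N$ is even, such that
\begin{equation*}d(X,Y)\gr(1-\varepsilon)\,m\inf_{T\in GL_N(\R)}\alpha_\bW(T)\,\beta_\bW\big((T^{-1})^t\big).\end{equation*}
\end{lemma}

\begin{proof}
Let $V$ consist of $N^5$ independent samples of each of the random vectors $F_{\ell,W_\ell}(G)$, $\ell\in{\cal L}$, and $G/(\lambda\sqrt N)$. Define $U$ independently in the same way, with $W'_\ell$ in place of $W_\ell$. Write $(v,u)$ for the Hermitian product if $N$ is even, and for the real inner product if $N$ is odd. With probability $1-o(1)$, all these points belong to the Euclidean unit ball and
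\begin{equation}\label{eq:cross}|(v,u)|\ls1/m\qquad\hbox{for all }v\in V,\ u\in U.\end{equation}
Indeed, if $v$ and $u$ come from the same line they are orthogonal. Two different lines share at most one point, and in this case \eqref{eq:cross} follows from Proposition~\ref{prop:flat}(a). If one of the two vectors is Gaussian, we condition on the other one. The Gaussian tail bound and a union bound over at most $N^{12}$ pairs give $|(v,u)|\ls\sqrt{2/N}\ls1/m$.

Next, fix $T$ with $\alpha_\bW(T)=1$. For every $x$ we have
\begin{equation}\label{eq:lip}\|Tx\|\ls(\E\|TG\|^2)^{1/2}\|x\|_2\ls\lambda\sqrt N\,\|x\|_2.\end{equation}
One of the distributions from which $V$ is sampled satisfies $\E\|Tv\|^2=1$. By \eqref{eq:lip} it also satisfies $\E\|Tv\|^4\ls3\lambda^4N^2$. The Paley--Zygmund inequality shows that $\|Tv\|^2\gr1-\varepsilon/2$ with probability at least $c/(\lambda^4N^2)$. So, with probability at least $1-\exp(-cN^3/\lambda^4)$, some $v\in V$ has this property.

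The unit sphere of $\alpha_\bW$ has a $(1/N)$-net of cardinality at most $(3N)^{N^2}$. A union bound and \eqref{eq:lip} show that, with probability $1-o(1)$,
\begin{equation*}\max_{v\in V}\|Tv\|\gr\sqrt{1-\varepsilon}\,\alpha_\bW(T)\quad\hbox{for all }T.\end{equation*}
In the same way, $\max_{u\in U}\|Su\|_*\gr\sqrt{1-\varepsilon}\,\beta_\bW(S)$ for all $S$.

We fix sets $V,U$ with these properties; in particular, $V$ spans $\R^N$. Let the unit ball of $X$ be the absolutely convex hull of $V$, taken over $\C$ if $N$ is even. By \eqref{eq:cross}, $\|u\|_{X^*}\ls1/m$ for all $u\in U$. Hence, for every invertible $T$,
\begin{equation*}\|T:X\to Y\|\gr\max_{v\in V}\|Tv\|,\qquad\|T^{-1}:Y\to X\|\gr m\max_{u\in U}\|(T^{-1})^tu\|_*,\end{equation*}
and the lemma follows.
\end{proof}

The main estimate of the paper is the next proposition, which is proved in Section~5.

\begin{proposition}\label{prop:main}
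If $N$ is large enough in terms of $\varepsilon$, there exists a configuration $\bW$ such that
\begin{equation*}\alpha_\bW(T)\,\beta_\bW\big((T^{-1})^t\big)\gr1-2\varepsilon\qquad\hbox{for all }T\in GL_N(\R).\end{equation*}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Lemma~\ref{lem:X} and Proposition~\ref{prop:main} give $d(X,Y)\gr(1-3\varepsilon)m$ for large $N$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of the main estimate}

Assume that Proposition~\ref{prop:main} fails. Then, after rescaling, for every configuration $\bW$ there is an invertible matrix $T=T(\bW)$ such that, with $S=(T^{-1})^t$,
\begin{equation}\label{eq:assume}\alpha_\bW(T)^2<1-2\varepsilon\qquad\hbox{and}\qquad\beta_\bW(S)^2<1-2\varepsilon.\end{equation}
Taking the first suitable matrix in an enumeration of $GL_N({\mathbb Q})$, we may assume that $T$ is a Borel function of $\bW$.

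Consider the spans of the first $h$ and of the next $h$ columns of a Haar unitary matrix of order $m$. Let $\pi$ be the law of this pair, conditioned on both subspaces belonging to ${\cal G}$. Both marginals of $\pi$ are bounded by $2\mu$. From now on $\bW$ is random: the pairs $(W_\ell,W_\ell')$ are independent and have law $\pi$. We set
\begin{equation*}L=m^{1/50},\qquad\Lambda=L^3,\qquad J=\lfloor m^{9/5}\rfloor,\end{equation*}
and recall that $N=m^{2+o(1)}$, $\kappa^2=m^{-1+o(1)}$ and $\eta^2=m^{1-o(1)}$.

\subsection{Choice of coordinates}

For an invertible matrix $A$ we may replace $T$ by $A^{-1}T$, $S$ by $A^tS$, and the norm $\|\cdot\|$ by $\|A\,\cdot\|$. This change of coordinates in $Y$ preserves the numbers $\|Tx\|$ and $\|Sx\|_*$, and the identity $T^tS=I$.

\begin{lemma}\label{lem:position}
There is a function $Z_0$ of $\bW$, taking at most $\exp(m^{4-1/50+o(1)})$ values, such that $\|T\|_\op\ls L$ and $\|S\|_\op\ls L$ after a change of coordinates in $Y$ which depends only on $Z_0$.
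\end{lemma}

\begin{proof}
We first make a fixed change of coordinates so that $T=I$ for one particular configuration. Set $r=\lambda^2N$. By \eqref{eq:assume}, $\E\|G\|^2\ls r$ and $\E\|G\|_*^2\ls r$. For every configuration and every orthogonal matrix $O$,
\begin{equation*}\tr(OT)=\E\langle TG,O^tG\rangle\ls(\E\|TG\|^2)^{1/2}(\E\|G\|_*^2)^{1/2}\ls r.\end{equation*}
So the singular values $s_i$ of $T$ satisfy $\sum_is_i\ls r$. The same argument for $S$ gives $\sum_i1/s_i\ls r$. It follows that all $s_i$ lie in $[1/r,r]$, and that at most $k=\lfloor4r/L\rfloor$ of them lie outside $[2/L,L/2]$.

Let $e_i$ be the left singular vectors of $T$, and put $A=I+\sum(s_i-1)e_ie_i^t$, where the sum runs over these exceptional indices. The singular values of $A^{-1}T$ lie in $[2/L,L/2]$, and $\|A^{-1}\|_\op\ls r$. We can write $A=I+A_1A_2^t$, where $A_1,A_2$ are $N\times k$ matrices with entries bounded by $r$.

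Round these entries to multiples of $N^{-5}$, and let $Z_0$ be the resulting approximation of $A$. It takes at most $\exp(CNk\log N)$ values, and $\|Z_0-A\|_\op\ls1/(2r)$. Hence the singular values of $Z_0^{-1}T$ lie in $[1/L,L]$.
\end{proof}

We work in these coordinates, keeping in mind that the norms $\|\cdot\|$ and $\|\cdot\|_*$ now depend on $Z_0$. Define
\begin{equation*}\varphi_0(y)=\inf_{w\in\R^N}\Big\{\frac12\|w\|^2+\Lambda\|y-w\|_2^2\Big\},\qquad\varphi(y)=\E\,\varphi_0(y+G/N).\end{equation*}
Define $\varphi_0'$ and $\varphi'$ in the same way from $\|\cdot\|_*$. The Moreau envelope $\varphi_0$ is convex and has a $2\Lambda$-Lipschitz gradient. Therefore $\varphi$ is smooth, its derivatives of order at least $2$ are bounded, and
\begin{equation}\label{eq:phi}0\ls\nabla^2\varphi\ls2\Lambda I,\qquad0\ls\varphi_0(y)\ls\varphi(y)\ls\E\,\varphi(y+G/N)\ls\frac12\|y\|^2+\frac{2\Lambda}N.\end{equation}
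The same holds for $\varphi'$ and $\|\cdot\|_*$. We also have
\begin{equation}\label{eq:young}\langle y,y'\rangle\ls\varphi(y)+\varphi'(y')+\frac{\|y\|_2^2+\|y'\|_2^2}{2\Lambda}.\end{equation}
To see this, write $y=w+e$ and $y'=w'+e'$. Then
\begin{align*}\langle y,y'\rangle&=\langle w,w'\rangle+\langle e,y'\rangle+\langle y,e'\rangle-\langle e,e'\rangle\\
&\ls\frac12\|w\|^2+\frac12\|w'\|_*^2+\frac{\Lambda+1}2\big(\|e\|_2^2+\|e'\|_2^2\big)+\frac{\|y\|_2^2+\|y'\|_2^2}{2\Lambda},\end{align*}
and we take the infimum over $w$ and $w'$.

\subsection{Partial information about the operator}

For $\ell\in{\cal L}$, $W\in{\cal G}$, $t\in[0,1]$ and $b\in\R^D$ let
\begin{equation*}M_{\ell,W}(t,b)=\E F_{\ell,W}(b+\sqrt{1-t}\,G),\end{equation*}
and let $\sigma_{\ell,W}(t,b)$ be its derivative in $b$. This is an $N\times D$ matrix of rank at most $2m$ and of operator norm at most $\kappa$. Also, $\|M_{\ell,W}\|_2\ls1$. If $B$ is a standard Brownian motion in $\R^D$, then
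\begin{equation}\label{eq:mart}M_{\ell,W}(t,B_t)=\int_0^t\sigma_{\ell,W}(s,B_s)\,dB_s,\end{equation}
because $F_{\ell,W}$ has mean zero.

An {\it observation} is a random tuple $O=(\ell,W_\ell,W'_\ell,t,b,x,x')$. Here $\ell$ is uniform in ${\cal L}$, $t$ is uniform in $[0,1]$, $b$ has law $N(0,tI_D)$ given $t$, and
\begin{equation*}x=TM_{\ell,W_\ell}(t,b)+G/N,\qquad x'=SM_{\ell,W'_\ell}(t,b)+G'/N.\end{equation*}
The variables $\ell,(t,b),G,G'$ are independent of each other and of $\bW$. Let $O_1,O_2,\ldots$ be observations which are independent given $\bW$, and set $Z_j=(Z_0,O_1,\ldots,O_j)$.

Let $z\in\R^{2N^2}$ be the vector of all entries of $T$ and $S$, so that $\|z\|_2^2\ls2NL^2$. Consider the martingales
\begin{equation*}\overline z_j=\E[z\,|\,Z_j],\qquad\rho_j=\E[zz^t\,|\,Z_j]+\frac1NI.\end{equation*}
We have $\rho_j\gr I/N$ and $\tr\rho_j\ls4NL^2$. So the numbers $\E\|\overline z_j\|_2^2+\E\,\tr(\rho_j\log\rho_j)$ are bounded in absolute value by $CNL^2\log N$. By the martingale property, their increments are equal to the left hand side of \eqref{eq:plateau} below. Since $NL^2/J=m^{0.24+o(1)}$, there is an index $j<J$ such that
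\begin{equation}\label{eq:plateau}\E\|\overline z_{j+1}-\overline z_j\|_2^2+\E\,{\cal D}(\rho_{j+1}\|\rho_j)\ls m^{1/4}.\end{equation}
We fix this $j$ and write $Z=Z_j$.

Next we define substitutes for $TF_{\ell,W}$ and $SF_{\ell,W}$ which depend on $T$ only through $Z$. Let $z^{(0)}=\overline z_j$, and let $z^{(1)},\ldots,z^{(2N^2)}$ be the columns of the square root of the conditional covariance matrix of $z$ given $Z$. Each $z^{(i)}$ is a pair of matrices $(R_i,R_i')$. Since $\sum_{i\gr0}z^{(i)}(z^{(i)})^t=\E[zz^t\,|\,Z]$, we have
\begin{equation}\label{eq:kraus}\sum_{i\gr0}R_i^tR_i'=I,\qquad\sum_{i\gr0}R_i^tR_i\ls L^2I,\qquad\sum_{i\gr0}(R_i')^tR_i'\ls L^2I.\end{equation}
Let $B=B^{(0)},B^{(1)},\ldots$ be independent Brownian motions in $\R^D$, which are independent of everything else. Put
\begin{equation*}y_{\ell,W}=\sum_{i\gr0}R_i\int_0^1\sigma_{\ell,W}(t,B_t)\,dB^{(i)}_t,\qquad y'_{\ell,W}=\sum_{i\gr0}R'_i\int_0^1\sigma_{\ell,W}(t,B_t)\,dB^{(i)}_t,\end{equation*}
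and
\begin{equation*}f_Z(\ell,W)=\E_B\,\varphi(y_{\ell,W}),\qquad f'_Z(\ell,W)=\E_B\,\varphi'(y'_{\ell,W}),\end{equation*}
where $\E_B$ is the expectation with respect to the Brownian motions only. In the next two subsections we estimate
\begin{equation*}\Theta=\E\big[f_Z(\ell,W_\ell)+f'_Z(\ell,W'_\ell)\big],\end{equation*}
where $\ell$ is uniform in ${\cal L}$ and independent of $(\bW,Z)$.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have $\Theta\ls1-2\varepsilon+o(1)$.
\end{lemma}

\begin{proof}
We show that $\E f_Z(\ell,W_\ell)\ls\frac12(1-2\varepsilon)+o(1)$; the proof for $f'_Z$ is the same. Fix $Z$, $\ell$ and $W_\ell$, and omit the indices from $F$, $M$, $\sigma$ and $y$. Define
\begin{equation*}Y_{t,b}=\sum_{i\gr0}R_i\int_t^1\sigma(s,b+B_s-B_t)\,dB_s^{(i)},\qquad\psi(t,b,x)=\E_B\,\varphi(x+Y_{t,b}).\end{equation*}
Let $H=\nabla_x^2\psi$, and let $K$ be the $N\times D$ matrix of the mixed derivatives of $\psi$ in $x$ and $b$. Since $\sigma$ is smooth with bounded derivatives, $\psi$ is a classical solution of the backward Kolmogorov equation
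\begin{equation}\label{eq:kolm}\partial_t\psi+\frac12\Delta_b\psi+\tr(K^tR_0\sigma)+\frac12\sum_{i\gr0}\tr(HR_i\sigma\sigma^tR_i^t)=0,\qquad\psi(1,b,x)=\varphi(x).\end{equation}

By \eqref{eq:phi}, $\|H\|_\op\ls2\Lambda$. For a unit vector $e\in\R^D$, let $\partial_e$ denote the derivative in $b$ in the direction $e$. Using \eqref{eq:kraus} and applying It\^o's isometry twice, we get
\begin{equation*}\E_B\|\partial_eY_{t,b}\|_2^2\ls L^2\int_t^1\E_B\|\partial_e\sigma(s,b+B_s-B_t)\|_\HS^2\,ds\ls L^2\,\E_B\|\partial_eF(b+B_1-B_t)\|_2^2\ls L^2\kappa^2.\end{equation*}
Since $Ke=\E_B[\nabla^2\varphi(x+Y_{t,b})\,\partial_eY_{t,b}]$, it follows that $\|K\|_\op\ls2\Lambda L\kappa$.

Now we condition on $\bW$ as well, so that $T$ is fixed. We apply It\^o's formula to $\psi(t,B_t,x_t)$, where $x_t=G/N+TM(t,B_t)$. By \eqref{eq:mart}, $dx_t=T\sigma\,dB_t$. Using \eqref{eq:kolm} and averaging over everything, we obtain
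\begin{equation}\label{eq:ito}\E\,\varphi\big(G/N+TF(B_1)\big)-\E\,\varphi(G/N+y)=\E\,\tr\big(K^t(T-R_0)\sigma\big)+\frac12\,\E\,\tr\big({\cal A}\,(zz^t-\E[zz^t\,|\,Z])\big).\end{equation}
Here $t$ is uniform in $[0,1]$, the matrices $K,H,\sigma$ are evaluated at $(t,B_t,x_t)$, and ${\cal A}=(H\oplus0)\otimes\sigma\sigma^t$. In other words, ${\cal A}$ is the symmetric matrix of the quadratic form $z\mapsto\tr(HT\sigma\sigma^tT^t)$.

Jointly with $(\bW,Z)$, the tuple $(\ell,W_\ell,t,B_t,x_t)$ has the same law as the corresponding part of $O_{j+1}$. We may therefore regard $K$, $\sigma$ and ${\cal A}$ as functions of $Z_{j+1}$. Conditioning on $Z_{j+1}$, we replace $T$ by $\E[T\,|\,Z_{j+1}]$ in the first term on the right of \eqref{eq:ito}. The second term becomes $\frac12\E\,\tr({\cal A}(\rho_{j+1}-\rho_j))$.

We have $\|K\sigma^t\|_\HS\ls2\Lambda L\kappa^2\sqrt{2m}$. By \eqref{eq:plateau}, the absolute value of the first term is at most
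\begin{equation*}m^{1/8}\cdot2\Lambda L\kappa^2\sqrt{2m}=m^{0.125+0.08-0.5+o(1)}=o(1).\end{equation*}
For the second term, note that $\|{\cal A}\|_\op\ls2\Lambda\kappa^2\ls1/\sqrt m$ and $\tr((\sigma\sigma^t)^2)\ls2m\kappa^4$. For every possible value of $z$,
\begin{equation*}z^t{\cal A}^2z=\tr\big(H^2T(\sigma\sigma^t)^2T^t\big)\ls8\Lambda^2L^2m\kappa^4,\qquad\frac1N\tr{\cal A}^2\ls8\Lambda^2m\kappa^4.\end{equation*}
So $\tr(\rho_j{\cal A}^2)\ls16\Lambda^2L^2m\kappa^4=m^{-0.84+o(1)}$. Lemma~\ref{lem:GT} with $s=\sqrt m$, together with \eqref{eq:plateau}, gives
\begin{equation*}\E\,|\tr({\cal A}(\rho_{j+1}-\rho_j))|\ls m^{-1/4}+m^{-0.34+o(1)}=o(1).\end{equation*}
Thus \eqref{eq:ito} is $o(1)$. From \eqref{eq:phi} and \eqref{eq:assume} we conclude that
\begin{equation*}\E f_Z(\ell,W_\ell)\ls\E\,\varphi(G/N+y)\ls\frac12\E\|TF(B_1)\|^2+o(1)\ls\frac12(1-2\varepsilon)+o(1).\qedhere\end{equation*}
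\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
We have $\Theta\gr1-\varepsilon-o(1)$.
\end{lemma}

\begin{proof}
Fix $Z$ and $\ell$. Let $W,W'\in{\cal G}$ satisfy $\|P_W-P_{W'}\|_\HS\ls\eta$. By It\^o's isometry, \eqref{eq:kraus}, \eqref{eq:mart} and Proposition~\ref{prop:flat}(c),
\begin{equation*}\E_B\langle y_{\ell,W},y'_{\ell,W'}\rangle=\int_0^1\E_B\,\tr\big(\sigma_{\ell,W}^t\sigma_{\ell,W'}\big)\,dt=\E\langle F_W(G),F_{W'}(G)\rangle\gr1-\varepsilon.\end{equation*}
Similarly, $\E_B\|y_{\ell,W}\|_2^2\ls L^2$ and $\E_B\|y'_{\ell,W'}\|_2^2\ls L^2$. So \eqref{eq:young} gives
\begin{equation*}f_Z(\ell,W)+f'_Z(\ell,W')\gr\gamma:=1-\varepsilon-1/L.\end{equation*}
We apply Lemma~\ref{lem:threshold} and use the fact that the marginals of $\pi$ are bounded by $2\mu$. For all fixed $Z$ and $\ell$, this gives
\begin{equation}\label{eq:fresh}\pi\big(\{(W,W'):f_Z(\ell,W)+f'_Z(\ell,W')<\gamma\}\big)\ls4q=\exp(-m^{2-o(1)}).\end{equation}

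It remains to account for the dependence between $Z$ and $(W_\ell,W_\ell')$. Split $Z$ into two parts,
\begin{equation*}Z'=(\ell_i,W_{\ell_i},W'_{\ell_i},t_i,b_i)_{i\ls j}\qquad\hbox{and}\qquad Z''=\big(Z_0,(x_i,x_i')_{i\ls j}\big).\end{equation*}
Given $Z'$, the pairs $(W_\ell,W'_\ell)$ with $\ell\notin\{\ell_1,\ldots,\ell_j\}$ are independent and have law $\pi$. By the chain rule, Lemma~\ref{lem:position} and (I2),
\begin{equation*}I(\bW;Z''\,|\,Z')\ls m^{4-1/50+o(1)}+JN\log(1+NL^2)\ls m^{4-1/50+o(1)}.\end{equation*}
We condition on $Z'$ and apply (I3) and \eqref{eq:fresh} to each of the unobserved lines. Then we sum over these lines using (I1). Since there are $m^2$ lines and at most $J$ have been observed,
\begin{equation*}{\mathbb P}\big(f_Z(\ell,W_\ell)+f'_Z(\ell,W'_\ell)<\gamma\big)\ls\frac J{m^2}+\frac{m^{-2}I(\bW;Z''\,|\,Z')+\log2}{\log(1/4q)}\ls m^{-1/5}+m^{-1/50+o(1)}.\end{equation*}
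The functions $f_Z$ and $f'_Z$ are non-negative, so $\Theta\gr(1-o(1))\gamma$.
\end{proof}

For large $N$, Lemma~\ref{lem:upper} and Lemma~\ref{lem:lower} contradict each other. This proves Proposition~\ref{prop:main}, and with it Theorems~\ref{th:main}, \ref{th:complex} and \ref{th:real}. \hfill$\Box$

\begin{remark}\rm
If an $N$-dimensional real space $X$ underlies a complex normed space, then $d(X,\ell_2^N)\ls\sqrt{N/2}$ by John's theorem. So the constant in the second assertion of Theorem~\ref{th:main} cannot be improved, and a better bound for $r_n(\R)$ requires spaces of a different kind. Our proof uses complex scalars in an essential way in Proposition~\ref{prop:flat}, where each coordinate moves along a circle. We do not know whether $r_n(\R)=(1-o(1))\sqrt n$.
\end{remark}

\footnotesize
\bigskip

\noindent{\bf Keywords:} Banach--Mazur compactum, John's theorem, random normed spaces, concentration of measure, mutual information.

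\noindent{\bf 2020 MSC:} Primary 46B20; Secondary 46B06, 46B09, 52A23.

\end{document}
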